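\documentclass[reqno]{amsart}

\usepackage{amsfonts,amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{{\mathbb R}}
\newcommand{\Sn}{{\mathbb S}^n}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The obstructions to prescribed mean curvature]{The obstructions to the existence of immersed hypersurfaces of prescribed mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine all the obstructions to the existence of a closed immersed hypersurface of mean curvature $H$ in $\R^{n+1}$, $n\geq 2$, which survive a uniformly small change of $H$. They are inequalities of Kazdan--Warner type, given by a pair of vector fields. This yields a necessary and sufficient condition for existence outside a nowhere dense set of continuous functions $H$. In the plane we obtain a criterion with no exceptional set for positive $H$ which does not decay too fast: a closed immersed solution, or merely a bounded one, forces a convex one.
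\end{abstract}

\maketitle

\section{Introduction}

Given a function $H$ on $\R^{n+1}$, is there a closed hypersurface whose mean curvature at each of its points $x$ equals $H(x)$? For surfaces, with a further request on the genus, this is Problem 59 in Yau's list \cite{Yau}. Sufficient conditions have been obtained from barriers \cite{TW}, from variational and perturbative methods \cite{CM02,CM04}, and from min-max theory \cite{ZZ,Maz}; see \cite{MZ} for a recent account and \cite{CC} for planar curves. Much less is known about necessary conditions. The model is the identity of Kazdan and Warner \cite{KW}, and its best known counterpart in this problem is the following result.

\begin{thm}[Kirsch, Kirsch--Laurain \cite{KL}]\label{tKL}
Let $H$ be Lipschitz on $\R^{n+1}$, with $\langle\nabla H,e\rangle>0$ almost everywhere for some vector $e$. Then $H$ is not the mean curvature of a closed embedded hypersurface. If $n=1$ and $H>0$, it is not the curvature of a closed immersed curve.
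\end{thm}

The authors of \cite{KL} look for conditions on $H$ which rule out closed solutions, and they leave the immersed case open for $n\geq2$. Here we ask for the complete list of such conditions.

In what follows a \emph{hypersurface} is a closed immersed hypersurface $\Sigma$ with a chosen unit normal $\nu$. Its mean curvature is $H_\Sigma=\dv_\Sigma\nu$. For a vector field $X$ and a unit vector $\nu$ we set $\dv_\nu X=\dv X-\langle DX\,\nu,\nu\rangle$. We write $K_\eps$ for the open $\eps$-neighborhood of a set $K$.

\begin{defi}\label{dobs}
A continuous function $H$ is \emph{obstructed} on a compact set $K$ if there are smooth vector fields $X,Y$ on $\R^{n+1}$, with $\dv Y=0$, such that
\begin{equation}\label{pair}
\dv_\nu X+\langle Y-HX,\nu\rangle>0\quad\text{on }K\times\Sn .
\end{equation}
\end{defi}

The left-hand side of \eqref{pair} has integral zero on any hypersurface of mean curvature $H$. Hence no such hypersurface lies in $K$. Our main result is that for $n\geq2$ there is no other stable obstruction.

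\begin{thm}\label{t1}
Let $n\geq2$, let $H$ be continuous on an open set $\Omega\subset\R^{n+1}$, and let $K\subset\Omega$ be compact and nonempty. Exactly one of the following holds.
\begin{enumerate}[(i)]
\item $H$ is obstructed on $K$.
\item For every $\eps>0$ there is a smooth hypersurface $\Sigma\subset K_\eps\cap\Omega$ with $|H_\Sigma-H|<\eps$.
\end{enumerate}
\end{thm}

In the second case one obtains exact solutions for an open set of functions close to $H$.

\begin{thm}\label{t2}
Let $n\geq 2$ and assume that $H$ is not obstructed on $K$. For every small $\eps>0$ there is $\varphi\in C^\infty_c(K_\eps)$, with $|\varphi|\leq12\eps$, such that every continuous $\tilde H$ with $|\tilde H-H-\varphi|\leq\eps$ is the mean curvature of a hypersurface in $K_\eps$. This hypersurface is of class $W^{2,p}$ for all $p<\infty$, and it is smooth if $\tilde H$ is.

Consequently, for all $H$ outside a nowhere dense subset of $C^0(\Omega)$, with the uniform or the Whitney topology, the following are equivalent:
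\begin{enumerate}[(a)]
\item $H$ is the mean curvature of a hypersurface in $\Omega$;
\item $H$ is not obstructed on some compact subset of $\Omega$.
\end{enumerate}
\end{thm}

Thus, for generic $H$, solvability is decided by an inequality which is linear in $(X,Y)$. No sign, symmetry, smallness or asymptotic condition on $H$ is needed. We do not decide what happens for $H$ in the exceptional set. The perturbation $\varphi$ is small only in the uniform norm, so it need not preserve monotonicity, and we do not control the topology of $\Sigma$.

\begin{rem}
Changing $\nu$ into $-\nu$ shows that \eqref{pair} is equivalent to $\dv_\nu X>|\langle Y-HX,\nu\rangle|$. So if $(X,Y)$ obstructs $tH$ with $|t|\geq1$, then $(X,Y/t)$ obstructs $H$. Solvability in the sense of (ii) is therefore monotone: if it holds for $H$, it holds for $tH$ whenever $|t|\geq1$.
\end{rem}

\begin{rem}
Let $H=h(x_{n+1})$ with $h$ smooth, $h>0$ and $h'>0$. Let $e=e_{n+1}$ and $x'=x-x_{n+1}e$, and take $X=-e/h+\eta x'$ and $Y=-e$. The left-hand side of \eqref{pair} is
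$$
\frac{h'}{h^2}\,(1-\nu_{n+1}^2)+\eta\,\big(\dv_\nu x'-h\langle x',\nu\rangle\big).
$$
The first term vanishes only at $\nu=\pm e$, where the second equals $\eta n$. So $H$ is obstructed on any compact set, by taking $\eta>0$ small. For such $H$, theorem \ref{tKL} therefore holds for immersed hypersurfaces of any dimension and topology. For spheres, see \cite[Proposition 4.1]{CM04}.
\end{rem}

\begin{rem}
Theorem \ref{t1} is false for $n=1$. Let $H=1$ and let $K$ be a circle of radius $3$. Integrating the left-hand side of \eqref{pair} twice over $K$ with the outer normal and once with the inner normal gives zero, so $H$ is not obstructed. But a curve of curvature close to $1$ cannot stay close to $K$.
\end{rem}

In the plane the list of obstructions is longer. Unit speed curves of curvature $H$ are the projections of the orbits of the vector field
$$
Z=\cos\vartheta\,\partial_1+\sin\vartheta\,\partial_2+H(x)\,\partial_\vartheta\quad\text{on }\R^2\times\mathbb S^1 .
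$$
A \emph{Lyapunov function} on $K$ is a smooth $\Phi$ with $Z\Phi>0$ on $K\times\mathbb S^1$. The pairs of definition \ref{dobs} correspond to the functions $\Phi$ which are affine in $(\cos\vartheta,\sin\vartheta)$.

\begin{thm}\label{t3}
Let $H$ be locally Lipschitz on $\R^2$, with $H(x)\geq c/(1+|x|)$ for some $c>0$. The following are equivalent.
\begin{enumerate}[(i)]
\item There is a closed embedded convex curve of curvature $H$.
\item There is a closed immersed curve of curvature $H$.
\item There is a compact set on which no Lyapunov function exists.
\item Some unit speed curve $\gamma:[0,\infty)\to\R^2$ of curvature $H$ does not tend to infinity.
\end{enumerate}
\end{thm}

So every obstruction for convex curves is an obstruction for immersed ones. This contains the planar part of theorem \ref{tKL}; see remark \ref{rKL}.

Several ideas below come from earlier work. The use of the Hahn--Banach theorem to produce either a generalized solution or a dual inequality follows Sullivan \cite{Sul}. Stationary varifolds play the role of an obstruction in White's work \cite{Wh09}. Approximating a measure on tangent planes by surfaces of large multiplicity goes back to Burago and Ivanov \cite{BI}. Small necks which transmit forces between sheets are the basic tool of gluing and doubling constructions \cite{Kap,KY,BP}. The flexibility of the one-sided condition $H_\Sigma>0$ is due to Lawson and Michelsohn \cite{LM}. The return map used for theorem \ref{t3} is the one used by Kozlov and Arnold on the flat torus; see \cite{Arn}.

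Section 2 fixes the notation, proves three lemmas, states a gluing proposition and outlines the argument. The three theorems are proved in section 3, and the gluing proposition in the appendix.

\section{Notations and preliminaries}

Except in section \ref{splane}, we assume $n\geq2$. Only the values of $H$ near $K$ matter, so we assume that $H$ is bounded and uniformly continuous on $\R^{n+1}$. Hypersurfaces are smooth unless otherwise stated, and may be disconnected. On any of them we have
\begin{equation}\label{ident}
\int_\Sigma\dv_\nu X=\int_\Sigma H_\Sigma\langle X,\nu\rangle,\qquad \int_\Sigma\langle Y,\nu\rangle=0\quad\text{if }\dv Y=0 .
\end{equation}
Let $P=\R^{n+1}\times\Sn$ be the space of \emph{contact elements}. For $z=(x,\nu)$ we write $\bar z=(x,-\nu)$. Each point of a hypersurface defines a contact element, and we use this map to push measures on $\Sigma$ forward to $P$.

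\begin{defi}
Let $V$ be a nonzero finite positive measure on $P$ with compact support. It is \emph{closed} if $\int\langle Y,\nu\rangle\,dV=0$ for all smooth $Y$ with $\dv Y=0$. It is \emph{$H$-stationary} if $\int\dv_\nu X\,dV=\int H\langle X,\nu\rangle\,dV$ for all smooth $X$. We denote by $S$ the projection of $\supp V$ to $\R^{n+1}$.
\end{defi}

\begin{lemma}\label{lHB}
If $H$ is not obstructed on $K$, there is a closed $H$-stationary measure with $S\subset K$.
\end{lemma}

\begin{proof}
The left-hand sides of \eqref{pair} form a linear subspace of $C^0(K\times\Sn)$ which misses the open cone of positive functions. By the Hahn--Banach theorem, some probability measure annihilates this subspace.
\end{proof}

The next lemma is the maximum principle of \cite{Wh10}. We recall the short proof.

\begin{lemma}\label{lmax}
Let $V$ be $H$-stationary. Let $\phi$ be smooth near $x\in S$ with $\nabla\phi(x)\neq0$, and assume that $\phi|_S$ has a local maximum at $x$. Then $\dv(\nabla\phi/|\nabla\phi|)(x)\leq|H(x)|$.
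\end{lemma}

\begin{proof}
We may assume that $\phi(x)=0$ and, after subtracting $|\cdot-x|^4$, that the maximum is strict. Let $\zeta=(\phi+\kappa)_+^2$ with $\kappa>0$ small. Near $S$, the field $X=\zeta\nabla\phi$ can be taken supported in a small ball around $x$. On $S$ we have
$$
\dv_\nu X\geq\zeta\Big(\frac2\kappa\,\big|\nabla\phi-\langle\nabla\phi,\nu\rangle\nu\big|^2+\dv_\nu\nabla\phi\Big).
$$
If the conclusion fails, then for small $\kappa$ the bracket exceeds $|H||\nabla\phi|$ for all $\nu$, wherever $\zeta>0$ on $S$. This contradicts stationarity.
\end{proof}

\begin{lemma}\label{lrelax}
Let $U$ be open and let $L$ be continuous on $U\times\Sn$, with $\int_\Sigma L\geq0$ for every hypersurface $\Sigma\subset U$. Then $\int L\,dV\geq0$ for every closed $V$ with $S\subset U$.
\end{lemma}

\begin{proof}
Extend $L$ to $U\times\R^{n+1}$ so that it is positively $1$-homogeneous in the second variable. If $u$ is smooth on $\R^{n+1}$ and $\nabla u$ has compact support in $U$, its regular level sets are hypersurfaces in $U$. The coarea formula then gives $\int L(x,\nabla u)\,dx\geq0$. By mollification the same holds for Lipschitz $u$.

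Mollifying $V$ in $x$, we may assume $V=dx\otimes V_x$, where the mass $a(x)$ of $V_x$ and the field $\int\nu\,dV_x$ are smooth. Since $V$ is closed, this field is a gradient $\nabla u$. Let $\pi_x$ be the image of $V_x/a(x)$ under $\nu\mapsto a(x)\nu$, with $\pi_x=\delta_0$ if $a(x)=0$. These are probability measures with uniformly bounded supports and barycenters $\nabla u(x)$.

For scalar functions, every such family is a gradient Young measure. This is the theorem of Kinderlehrer and Pedregal \cite{KP}, whose Jensen condition is automatic in the scalar case. So there are uniformly Lipschitz functions $u_k$, equal to $u$ outside a fixed compact subset of $U$, such that
$$
0\leq\int L(x,\nabla u_k)\,dx\longrightarrow\iint L(x,\xi)\,d\pi_x(\xi)\,dx=\int L\,dV .\qedhere
$$
\end{proof}

We shall average over small rigid motions. Fix a large ball containing all the hypersurfaces considered. A \emph{kernel of size $\sigma$} is a smooth, compactly supported probability density $\theta$ on the group of direct rigid motions, with $\theta(\mathrm{id})>0$, such that every $g\in\supp\theta$ moves the points of this ball by less than $\sigma$. For a compactly supported measure $\mu$ on $P$, the measure $\int\theta(g)\,g_*\mu\,dg$ has density
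$$
\theta*\mu(z')=\int k(z,z')\,d\mu(z).
$$
Here $k$ is smooth and nonnegative, $k(z,z)>0$, and $k(\bar z,\bar z')=k(z,z')$. The support of $\theta*\mu$ is $\supp\theta\cdot\supp\mu$.

\begin{defi}
A \emph{loaded hypersurface} is a hypersurface $\Sigma$ together with two continuous functions $f^+,f^-\geq0$, its \emph{loads}, and an open set $R\subset\Sigma$, its \emph{reserve}. The reserve may be empty, and its closure must be disjoint from $\supp f^+\cup\supp f^-$. The \emph{residual curvature} is $h=H_\Sigma-f^++f^-$.

To a finite family of loaded hypersurfaces $\Sigma_i$ with weights $w_i>0$ we associate the following measures on $P$:
$$
\mu^\pm=\sum_iw_i\,f_i^\pm\,dA_{\Sigma_i},\qquad\lambda=\sum_iw_i\,\mathbf 1_{R_i}\,dA_{\Sigma_i}.
$$
\end{defi}

The following proposition says that the loads can be removed by necks, provided that they are nearly the same at opposite contact elements. It is proved in the appendix.

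\begin{prop}\label{pglue}
There are constants $c>0$ and $C\geq1$, depending only on $n$, with the following property. Let $\eps>0$, and let $E\subset\R^{n+1}$ be compact, possibly empty. Let $\theta$ be a kernel of size $\sigma$, where $|H(x)-H(y)|\leq\eps$ whenever $|x-y|\leq2\sigma$. Consider a finite weighted family of loaded hypersurfaces such that:
\begin{enumerate}[(a)]
\item $|h_i-H|\leq\eps$ at the points of $\Sigma_i$ outside $E$;
\item for $s=\pm$ and all $z\in\supp(\theta*\mu^s)$,
$$
\theta*\mu^s(z)-\theta*\mu^s(\bar z)<c\,\eps\;\theta*\lambda(\bar z).
$$
\end{enumerate}
Then there is a hypersurface $\Sigma'\subset(\bigcup_i\Sigma_i)_{2\sigma}$ with $|H_{\Sigma'}-H|<C\eps$ outside $E_{2\sigma}$.

Moreover, given a point $y$ of some $\Sigma_i$ where $f_i^+>0$, we can arrange the following: for every $\nu\in\Sn$, the hypersurface $\Sigma'$ has a contact element $(x',\nu')$ with $|x'-y|<2\sigma$ and $|\nu'-\nu|<\sigma$.
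\end{prop}

We can now outline the proof of theorem \ref{t1}. Lemma \ref{lHB} gives a measure $V$, and we work in a thin neighborhood $U$ of $S$. Any hypersurface in $U$ has residual curvature $H$ for suitable loads, so the issue is condition (b). We first build reserves through all contact elements over $\overline U$, keeping their loads inside $U$. The delicate points are those of $\partial U$. If the loads of these reserves could not be balanced, the Hahn--Banach theorem would give a nonzero odd function $\Phi$ on $U\times\Sn$ satisfying an integral inequality on all hypersurfaces in $U$. Small convex bodies force $\Phi=\langle X(x),\nu\rangle$, and then $V$ forces $X=0$.

\section{Proof of the theorems}

\subsection{Proof of theorem \ref{t1}}

Assume (i). For small $\eps$, the left-hand side of \eqref{pair} is bounded below on $K_\eps\times\Sn$ by a constant $m>0$ independent of $\eps$. If $\Sigma$ is as in (ii), then \eqref{ident} gives
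$$
m|\Sigma|\leq\int_\Sigma(H_\Sigma-H)\langle X,\nu\rangle\leq\eps\,|\Sigma|\sup_{K_\eps}|X| ,
$$
which is impossible for small $\eps$.

Assume now that (i) fails, and let $V$ be given by lemma \ref{lHB}. Fix $\eps>0$. Choose $0<\rho<\eps/3$ such that $|H(x)-H(y)|\leq\eps/2$ whenever $|x-y|\leq2\rho$, and set $U=S_\rho$. It is enough to find a hypersurface in $S_{3\rho}$ whose mean curvature differs from $H$ by at most a dimensional constant times $\eps$.

\medskip
{\bf Step 1: a cap through each point of $\partial U$}

\medskip
\emph{We claim that every $y\in\partial U$ lies on a hypersurface $\Lambda\subset S_{2\rho}$ such that $|H_\Lambda-H|\leq\eps$ outside a compact set $E\subset U$.}

Choose coordinates $(\xi,t)\in\R^n\times\R$ such that $0\in S$ and $y=(0,\rho)$. Let $C_r=\{|\xi|\leq r,\ |t|\leq r\}$ with $r$ small. Since $S$ misses the open ball $B(y,\rho)$, we have $t\leq|\xi|^2/\rho$ on $S\cap C_r$. For $|\omega|=1$ set
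$$
b_r(\omega)=r^{-2}\max\big\{\,t-|r\omega-\xi|^2/\rho\ :\ (\xi,t)\in S\cap C_r\big\}.
$$
These functions are bounded by $1/\rho$ and are $4/\rho$-Lipschitz. So they converge uniformly to some $b$ along a sequence $r\to0$, to which we restrict. Fix $\eta>0$, and let $v$ be smooth on the closed unit disc with
$$
-\Delta v=|H(0)|+\eta,\qquad b+\eta<v<b+2\eta\ \text{ on the boundary}.
$$

We first show that $v(0)\geq0$. Otherwise the function $\phi=t-r^2v(\xi/r)$ is positive at the origin. For small $r$ it is negative on $S\cap\partial C_r$: on the side because $t\leq r^2b_r(\xi/r)$, on the bottom because $t=-r$, and the top does not meet $S$. So $\phi|_S$ has a local maximum inside $C_r$. The level sets of $\phi$ have mean curvature $|H(0)|+\eta+o(1)$, which contradicts lemma \ref{lmax}.

Set $\tilde v(\omega)=v(\omega)-v(0)-3\eta|\omega|^2$. Then $\tilde v(0)=0$, and $\tilde v<b_r$ on the boundary for small $r$. Consider the solid
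$$
W=\{|\xi|\leq r,\ \rho/2\leq t\leq\rho+r^2\tilde v(\xi/r)\}.
$$
Its top passes through $y$ and has mean curvature $|H(0)|+(6n+1)\eta+o(1)$ for the upward normal. Its bottom lies in $B(0,\rho)\subset U$.

Its side also lies in $U$. Indeed, let $(r\omega,t')$ be a point of the side, let $(\xi,t)\in S$ realize $b_r(\omega)$, and let $d=|r\omega-\xi|$. Then $0<t'-t<\rho-d^2/\rho$. So the squared distance between the two points is less than $d^2+(\rho-d^2/\rho)^2\leq\rho^2$.

We round off the edges of $\partial W$ inside $U$. We choose the outer normal if $H(0)\geq0$ and the inner one otherwise. For $\eta$ and $r$ small, this proves the claim.

\medskip
{\bf Step 2: all directions at the points of $\partial U$}

\medskip
Let $C_1=2C+1$. Let $\mathcal P$ be the set of $z\in P$ with the following property: $z$ is the contact element, at some point $p$, of a hypersurface $\Sigma\subset S_{2\rho}$ such that $|H_\Sigma-H|<C_1\eps$ holds at $p$ and outside a compact subset of $U$. Small rigid motions show that $\mathcal P$ is open. \emph{We claim that $\mathcal P$ contains $\overline U\times\Sn$.}

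For $z$ over $U$, take a small sphere through $z$ and deform it so that its mean curvature equals $H$ at that point.

Let now $y\in\partial U$, and let $\Lambda$ and $E$ be as in step 1. Choose a compact set $E'\subset U$ containing $E$ in its interior. Choose a continuous $\chi:\Lambda\to[0,1]$, supported in $\Lambda\setminus E$ and equal to $1$ outside $E'$. Let $\Lambda^-$ be $\Lambda$ with the opposite normal. We give it weight $1$, an empty reserve, and the loads
$$
f^\pm=\chi\,(-H_\Lambda-H)_\pm+\chi .
$$
Its residual curvature is $H$ outside $E'$, and $f^+(y)>0$.

Take a kernel $\theta$ of small size $\sigma$. For $g\in\supp\theta$, give $g\Lambda$ zero loads and the reserve $g(\Lambda\setminus E)$. Its residual curvature is within $2\eps$ of $H$ outside $E_\sigma$. If $z\in\supp(\theta*\mu^\pm)$, then $\bar z$ is a contact element of the reserve of one of these copies. That copy gives a positive contribution to $\theta*\lambda$ near $\bar z$. By compactness, finitely many copies with large enough weights ensure condition (b).

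We apply proposition \ref{pglue} with $2\eps$ in place of $\eps$ and the closure of $E'_\sigma$ in place of $E$. We get $\Sigma'$ with $|H_{\Sigma'}-H|<2C\eps$ at distance more than $3\sigma$ from $E'$. Given $\nu$, a rigid motion of size $O(\sigma)$ brings one of the contact elements of $\Sigma'$ to $(y,\nu)$. Since $y\notin U$, this shows that $(y,\nu)\in\mathcal P$ if $\sigma$ is small enough.

\medskip
{\bf Step 3: the reserves}

\medskip
By step 2 we can fix $0<\sigma<\rho/2$ such that the compact set $\mathcal Z=\overline{U_\sigma}\times\Sn$ is contained in $\mathcal P$. We also fix a kernel $\theta$ of size $\sigma$.

For $z\in\mathcal Z$, let $\Sigma$ and $p$ be as in the definition of $\mathcal P$. Choose a continuous $\chi:\Sigma\to[0,1]$ which equals $1$ where $|H_\Sigma-H|\geq C_1\eps$, and whose support lies over $U$ and does not contain $p$. We load $\Sigma$ with $f^\pm=\chi(H_\Sigma-H)_\pm$ and take a small neighborhood of $p$ as reserve. Then $|h-H|\leq C_1\eps$ everywhere.

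Finitely many of these loaded hypersurfaces, with weights $1$, give measures $\lambda_0$ and $\mu_0^\pm$ such that
\begin{equation}\label{reserve}
\theta*\lambda_0\geq c_0>0\ \text{ on }\mathcal Z,\qquad \supp\mu_0^\pm\subset U\times\Sn .
\end{equation}

\medskip
{\bf Step 4: balance the loads}

\medskip
For a measure $\mu$ on $U\times\Sn$, define $T\mu\in C^0(\mathcal Z)$ by $T\mu(z)=\theta*\mu(z)-\theta*\mu(\bar z)$. Consider all finite weighted families of loaded hypersurfaces contained in $U$, with empty reserves and with $|h-H|\leq\eps$. The pairs $(T\mu^+,T\mu^-)$ which they define form a convex cone $\mathcal C\subset C^0(\mathcal Z)^2$. \emph{We claim that $-(T\mu_0^+,T\mu_0^-)$ lies in the closure of $\mathcal C$.}

If not, there are signed measures $\beta^\pm$ on $\mathcal Z$ which define a linear form that is nonnegative on $\mathcal C$ and negative at this point. Set
$$
\Phi^\pm(z)=\int\big(k(z,z')-k(z,\bar z')\big)\,d\beta^\pm(z').
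$$
These functions are smooth and odd, that is, $\Phi^\pm(\bar z)=-\Phi^\pm(z)$. They satisfy $\int T\mu\,d\beta^\pm=\int\Phi^\pm d\mu$. By \eqref{reserve}, we reach a contradiction if we show that $\Phi^\pm=0$ on $U\times\Sn$.

Let $\Sigma\subset U$ be a hypersurface, and let $e$ and $\psi$ be continuous on $\Sigma$, with $|e|\leq\eps$ and $\psi\geq0$. The loads $f^\pm=(H_\Sigma-H-e)_\pm+\psi$ are allowed, so
$$
\int_\Sigma f^+\Phi^++f^-\Phi^-\geq0 .
$$
Taking $\psi$ large gives $\Phi^++\Phi^-\geq0$ on $U\times\Sn$. This sum is odd, so it vanishes. Writing $\Phi=\Phi^+$ and optimizing in $e$, we get
\begin{equation}\label{dual}
\int_\Sigma(H_\Sigma-H)\,\Phi\geq\eps\int_\Sigma|\Phi|\quad\text{for every hypersurface }\Sigma\subset U .
\end{equation}

Fix $x\in U$. Apply \eqref{dual} to $x+r\Sigma_0$, where $\Sigma_0$ is a positively curved convex hypersurface with support function $u$. Dividing by $r^{n-1}$ and letting $r\to0$, we obtain
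$$
\int_{\Sn}\Phi(x,\nu)\,\sigma_{n-1}(\nabla^2u+u\,\mathrm{Id})\,d\nu=\int_{\Sigma_0}H_{\Sigma_0}\Phi(x,\nu)\geq0 .
$$
Here $\sigma_{n-1}$ is the elementary symmetric function of degree $n-1$. For $u=1$ the integral vanishes, because $\Phi$ is odd. So its derivative at $u=1$ vanishes too:
$$
(n-1)\int_{\Sn}\Phi(x,\nu)\,(\Delta\psi+n\psi)\,d\nu=0\quad\text{for all }\psi\in C^\infty(\Sn).
$$
Since $n\geq2$, it follows that $\Phi(x,\cdot)$ is a spherical harmonic of degree one. Thus $\Phi=\langle X(x),\nu\rangle$ for a smooth vector field $X$ on $U$.

By \eqref{ident} and \eqref{dual}, lemma \ref{lrelax} applies to
$$
L=\dv_\nu X-H\langle X,\nu\rangle-\eps\,|\langle X,\nu\rangle| .
$$
Let $g$ be a rigid motion which moves the points of $S$ by less than $\rho$. The measure $g_*V$ is closed, is supported over $U$, and is $(H\circ g^{-1})$-stationary. Moreover $|H\circ g^{-1}-H|\leq\eps/2$ on its support. Hence
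$$
0\leq\int L\,d(g_*V)\leq-\frac\eps2\int|\langle X,\nu\rangle|\,d(g_*V),
$$
and $\langle X,\nu\rangle=0$ on the support of $g_*V$.

Given $x\in U$, pick $(x_0,\nu_0)\in\supp V$ with $|x-x_0|<\rho$. We can take for $g$ any small rotation around $x_0$, followed by the translation by $x-x_0$. So $X(x)$ is orthogonal to all unit vectors close to $\nu_0$, and $X(x)=0$. This proves the claim.

\medskip
{\bf End of the proof:}

\medskip
By step 4, we can add finitely many weighted loaded hypersurfaces in $U$ to those of step 3 in such a way that the whole family satisfies $|T\mu^\pm|<c\,\eps\,c_0$ on $\mathcal Z$. The functions $\theta*\mu^\pm$ are supported in $\mathcal Z$, so \eqref{reserve} gives condition (b). Proposition \ref{pglue}, with $E=\emptyset$ and $C_1\eps$ in place of $\eps$, gives a hypersurface $\Sigma'\subset S_{3\rho}$ with $|H_{\Sigma'}-H|<CC_1\eps$.\hfill$\square$

\subsection{Proof of theorem \ref{t2}}

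Theorem \ref{t1} gives an immersion $F:\Sigma\to K_\eps$ with $|H_\Sigma-H|<\eps$. After a small perturbation, any two sheets of $F$ meet transversally. We write $\mathcal H[u]$ for the mean curvature of the normal graph $F+u\nu$. We shall choose $\varphi$ so that two such graphs are barriers. The difficulty is that these graphs cross each other near the self-intersections of $F$.

\medskip
{\bf Step 1: the barriers}

\medskip
Let $D\subset\Sigma$ be the set of points $p$ such that $F(p)=F(q)$ for some $q\neq p$. It is the image of a closed immersed $(n-1)$-manifold. We cover it by compact sets $D_1,\dots,D_J$, each contained in an embedded $(n-1)$-disc. Let $d_j$ be the signed distance to that disc, defined near $D_j$. Let $0\leq\zeta_j\leq1$ be a cut-off function supported in the domain of $d_j$ and equal to $1$ near $D_j$.

Choose $\beta\in C_c^\infty(\R)$ with $\beta''=1$ on $[-1,1]$ and $\beta''\geq-1/(2J)$ everywhere. For small $r$ set
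$$
b=r^2\sum_j\zeta_j\,\beta(d_j/r),\qquad u^\pm=\pm\,(r^{3/2}-9\eps b),
$$
with $b=0$ if $D$ is empty. We have $|\nabla^ib|=O(r^{2-i})$ for $i\leq2$, and $\Delta b=\sum_j\zeta_j\beta''(d_j/r)+O(r)$. So $\Delta b\geq1/3$ on the $r$-neighborhood $D^r$ of $D$, and $\Delta b\geq-1$ everywhere. Also $u^-<0<u^+$, and
\begin{equation}\label{barrier}
\mathcal H[u^\pm]=H_\Sigma\pm9\eps\,\Delta b+o(1)\quad\text{as }r\to0 .
\end{equation}

Let $\Gamma^\pm$ be the graph of $u^\pm$. Suppose that the point of $\Gamma^+$ over $p$ coincides with the point of $\Gamma^-$ over $q$. Then $p$ and $q$ are a definite distance apart, and $|F(p)-F(q)|\leq4r^{3/2}$. By transversality they are within $O(r^{3/2})$ of $D$, so they lie in $D^r$.

Hence there are functions $\chi^\pm\in C_c^\infty(K_\eps;[0,1])$ such that $\chi^\pm=1$ on the part of $\Gamma^\pm$ over $\Sigma\setminus D^r$ and $\chi^\pm=0$ on $\Gamma^\mp$. Set $\varphi=12\eps(\chi^--\chi^+)$, and let $|\tilde H-H-\varphi|\leq\eps$. For small $r$, \eqref{barrier} gives on $\Gamma^+$
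$$
\mathcal H[u^+]>H+\eps\geq\tilde H\ \text{ over }D^r,\qquad \mathcal H[u^+]>H-11\eps\geq\tilde H\ \text{ elsewhere}.
$$
In the same way $\mathcal H[u^-]<\tilde H$ on $\Gamma^-$.

\medskip
{\bf Step 2: a solution between the barriers}

\medskip
Write $\mathcal H[u]=-a^{ij}(u,\nabla u)\nabla^2_{ij}u+a_0(u,\nabla u)$, where $a^{ij}(0,0)$ is the inverse of the metric. Fix an exponent $q>n$. There is $\gamma>0$ such that the operators $-a^{ij}\nabla^2_{ij}+1:W^{2,q}\to L^q$ have uniformly bounded inverses whenever the arguments of $a^{ij}$ are continuous and bounded by $\gamma$.

For $v\in C^1(\Sigma)$, let $\hat v=\max(u^-,\min(v,u^+))$, and let $\hat\nabla v$ be the radial retraction of $\nabla v$ onto the ball of radius $\gamma$. Define $u$ by
$$
-a^{ij}(\hat v,\hat\nabla v)\nabla^2_{ij}u+u=\hat v-a_0(\hat v,\hat\nabla v)+\tilde H(F+\hat v\nu).
$$
The map $v\mapsto u$ is continuous on $C^1(\Sigma)$. Its image is bounded in $W^{2,q}$, independently of $r$ and $\tilde H$. By Schauder's theorem it has a fixed point $u$.

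Suppose that $u-u^+$ has a positive maximum at $p$. Then $\nabla u(p)=\nabla u^+(p)$ has norm less than $\gamma$. Near $p$, the function $-a^{ij}\nabla^2_{ij}(u-u^+)$ agrees with a continuous function whose value at $p$ is
$$
u^+-u+\tilde H(F+u^+\nu)-\mathcal H[u^+]<0 .
$$
This contradicts Bony's maximum principle \cite{Bony}. So $u\leq u^+$, and likewise $u\geq u^-$.

In particular $|u|\leq2r^{3/2}$. Interpolation with the $W^{2,q}$ bound gives $|\nabla u|<\gamma$ for small $r$. The truncations are then inactive, and $\mathcal H[u]=\tilde H(F+u\nu)$. The regularity statements follow from linear elliptic theory.

\medskip
{\bf End of the proof:}

\medskip
The identities \eqref{ident} hold for $W^{2,p}$ hypersurfaces, so (a) always implies (b). Let $\mathcal E$ be the interior of the set of functions satisfying (a). We have just shown that every $H$ satisfying (b) lies in $\overline{\mathcal E}$. This holds for both topologies, because the functions $\varphi$ are supported in a fixed compact set. So the functions which satisfy (b) but not (a) lie in $\overline{\mathcal E}\setminus\mathcal E$, which is nowhere dense.\hfill$\square$

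\subsection{Proof of theorem \ref{t3}}\label{splane}

It is clear that (i) implies (ii). Also (ii) implies (iii), since a Lyapunov function cannot increase along a closed orbit.

Suppose that (iv) fails, and let $K$ be compact. Let $\phi_t$ be the flow of $Z$ and let $f(x,\vartheta)=\dist(x,K)$. Every orbit leaves $K\times\mathbb S^1$. By compactness there is $T$ such that $f_T=\frac1T\int_0^Tf\circ\phi_t\,dt$ is positive on $K\times\mathbb S^1$. The locally Lipschitz function
$$
\Phi=\frac1T\int_0^T(T-t)\,f\circ\phi_t\,dt
$$
satisfies $Z\Phi=f_T-f$. The right-hand side is continuous, and positive on $K\times\mathbb S^1$. So a mollification of $\Phi$ is a Lyapunov function on $K$. Hence (iii) implies (iv).

Assume finally (iv). Since $H>0$, we can parametrize the curves of curvature $H$ by the angle $\vartheta\in\R$. They solve
\begin{equation}\label{angle}
\frac{dx}{d\vartheta}=\frac{(\cos\vartheta,\sin\vartheta)}{H(x)} .
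\end{equation}
The right-hand side is locally Lipschitz, $2\pi$-periodic in $\vartheta$, and has at most linear growth. So the solutions are global, and $x(0)\mapsto x(2\pi)$ is an orientation preserving homeomorphism $\Psi$ of the plane.

Along the curve given by (iv), the angle tends to $+\infty$, since the length is finite on bounded intervals of $\vartheta$. As the curve returns to a compact set at arbitrarily large angles, the corresponding forward orbit of $\Psi$ has an accumulation point. This point is nonwandering.

By Brouwer's theorem \cite{Br,Fr}, an orientation preserving homeomorphism of the plane which has a nonwandering point has a fixed point. A fixed point of $\Psi$ gives a closed curve of curvature $H>0$ and total curvature $2\pi$. Such a curve is embedded and convex.\hfill$\square$

\begin{rem}\label{rKL}
Let $H>0$ be as in theorem \ref{tKL} with $n=1$. Suppose that some curve $\gamma:[0,\infty)\to\R^2$ of curvature $H$ is bounded, and let $m>0$ be the infimum of $H$ along it. Choose a smooth $\zeta>m/2$ with $\zeta'>0$ and $\zeta(t)=t$ for $t\geq m$. Theorem \ref{t3}, applied to $\zeta\circ H$, gives a convex curve of curvature $\zeta\circ H$. It bounds a domain $D$ on which $\int_D\nabla(\zeta\circ H)=0$, contradicting monotonicity. So there are no bounded solutions at all, and in particular no closed ones.
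\end{rem}

\appendix

\section{Proof of Proposition \ref{pglue}}

We first describe a single neck. We then place many half-necks on each hypersurface, and finally we pair them.

Fix a smooth radial $\psi\geq0$ on $\R^n$, compactly supported in the open unit ball, with integral $1$. For $a>0$ let $\psi_a=a^{-n}\psi(\cdot/a)$. Let $w_a$ be the radial, compactly supported solution of $-\Delta w_a=\delta_0-\psi_a$. It vanishes for $|\zeta|\geq a'$, for some $a'<a$. It differs by a smooth function from the fundamental solution $G$ of $-\Delta$. We also regard radial functions as functions of the radius.

All necks have the same radius $\tau$, which is related to a small parameter $\delta$ by
$$
|\mathbb S^{n-1}|\,\tau^{n-1}=\delta^n .
$$
Note that $\tau=o(\delta)$. For $s=\pm1$ and $h_0\in\R$, the \emph{half-neck of sign $s$ and curvature $h_0$} is the graph, with upward normal, of a radial function $u(t)$, $t\geq\tau$, such that
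\begin{equation}\label{del}
\frac{-u'}{\sqrt{1+u'^2}}=p(t):=s\Big(\frac\tau t\Big)^{n-1}+\frac{h_0}n\,\big(t-\tau^nt^{1-n}\big).
\end{equation}
For $\tau\leq t\leq1/(2|h_0|)$ we have $1-|p|\geq(t-\tau)/(2t)$. So $u$ is well defined, and its oscillation on $[\tau,O(\delta)]$ is $O(\delta)$. The mean curvature of the graph is $t^{1-n}(t^{n-1}p)'=h_0$: it is a piece of a Delaunay hypersurface. It ends on a round $(n-1)$-sphere of radius $\tau$, its \emph{waist}, where its normal is $s$ times the outer radial vector.

The \emph{position} of the half-neck is the contact element made of the center of the waist and the upward unit vector. We use the same words for the images of half-necks under rigid motions.

\begin{lemma}\label{lneck}
Let $a,A,\eps>0$ and $s=\pm1$. There is $b>0$ such that the following holds for small $\delta$. Let $g$ be smooth on $\{|\xi|\leq a\delta\}$, with
$$
g(0)=0,\qquad\nabla g(0)=0,\qquad|\nabla^2g|+\delta|\nabla^3g|\leq A .
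$$
Let $H_g$ be the mean curvature of its graph, and set $\hat h(\xi)=H_g(\xi)-s\psi_a(\xi/\delta)$. Then there is a function $\hat g=O(\delta)$ on $\{\tau\leq|\xi|\leq a\delta\}$ such that:
\begin{enumerate}[(i)]
\item $\hat g=g$ near $|\xi|=a\delta$;
\item over $\{|\xi|\leq b\delta\}$, the graph of $\hat g$ is a half-neck of sign $s$ and curvature $\hat h(0)$;
\item $|H_{\hat g}-\hat h|\leq\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $W(\zeta)=\delta^{-2}g(\delta\zeta)+s\,w_a(\zeta)$ and $h_0=\hat h(0)$. Away from the origin we have $-\Delta W(\zeta)=\hat h(\delta\zeta)+O(\delta^2)$. By Taylor's formula,
$$
W=sG+\mathrm{const}-\frac{h_0}{2n}|\zeta|^2+q+q_1 .
$$
Here $q$ is a harmonic quadratic form with bounded coefficients, and $|\nabla^jq_1|=O(|\zeta|^{3-j})$ for $j\leq2$. The bounds depend only on $n$, $a$ and $A$.

Given small $b_1,\eta>0$, there are $b>0$ and a logarithmic cut-off function $0\leq\chi\leq1$ such that $\chi=1$ for $|\zeta|\leq2b$, $\chi=0$ for $|\zeta|\geq b_1$, and $|\zeta||\nabla\chi|+|\zeta|^2|\nabla^2\chi|\leq\eta$. Set $\tilde W=W-\chi\,(q+q_1)$. Then $\Delta\tilde W-\Delta W=O(b_1+\eta)$. We fix $b_1$ and $\eta$ so that this error, and the oscillation of $\hat h$ on $\{|\xi|\leq b_1\delta\}$, are less than $\eps/4$.

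On $\{|\xi|\geq b\delta\}$, the function $\delta^2\tilde W(\xi/\delta)$ has gradient $O(\delta)$ and Hessian $O(1)$. So its graph has mean curvature $-\Delta\tilde W+o(1)$.

For $b\leq t=|\zeta|\leq2b$, the function $\tilde W$ is radial and
$$
-\tilde W'(t)=\frac{s\,t^{1-n}}{|\mathbb S^{n-1}|}+\frac{h_0t}n=\frac{p(\delta t)}\delta+O(\tau),
$$
and this relation can be differentiated. So with a suitable additive constant in \eqref{del}, $\delta^{-2}u(\delta\zeta)-\tilde W(\zeta)$ tends to $0$ in $C^2$ on this annulus. We obtain $\hat g$ by interpolating there between $u$ and $\delta^2\tilde W(\cdot/\delta)$.
\end{proof}

We now prove the proposition. We use a large parameter $L$, which is fixed first, and then let $\delta\to0$. Terms $O(L^{-1/2})$ are uniform in $\delta$, and terms $o(1)$ tend to zero for fixed $L$. In steps 1 and 2 we work on one hypersurface $\Sigma=\Sigma_i$, with distance $d$, and drop the index $i$.

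\medskip
{\bf Step 1: replace the loads by half-necks}

\medskip
Take a maximal $\sqrt L\delta$-separated subset of $\Sigma$, and let $Q$ range over its Voronoi cells. Each cell has diameter at most $2\sqrt L\delta$ and contains the ball of radius $\sqrt L\delta/2$ around its center. In the concentric ball of radius $\sqrt L\delta/4$ we place $\lfloor\delta^{-n}\int_Qf^s\rfloor$ points of sign $s$, for $s=\pm$. By comparing volumes, we can take all these points $4\kappa\delta$-separated, where $\kappa\in(0,1)$ depends only on $n$ and $\sup f^\pm$. We call them $p_j$ and their signs $s_j$. For any continuous function $\phi$,
\begin{equation}\label{quad}
\Big|\delta^n\sum_{s_j=s}\phi(p_j)-\int_\Sigma\phi f^s\Big|\leq\sum_Q|Q|\,\Big(\sup f^s\cdot\operatorname*{osc}_Q\phi+O(L^{-n/2})\sup_Q|\phi|\Big).
\end{equation}
Let $d_j=d(\cdot,p_j)$. Applying \eqref{quad} to $\phi=\psi_{L\delta}(d(p,\cdot))$ gives, uniformly in $p\in\Sigma$,
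$$
\sum_js_j\,\psi_L(d_j/\delta)=f^+-f^-+O(L^{-1/2})+o(1).
$$
Set
$$
u=\delta^2\sum_js_j\,(w_L-w_\kappa)(d_j/\delta).
$$
The singularities cancel, so $u$ is smooth. For fixed $L$, the number of terms which are nonzero at a given point is bounded. Hence $|\nabla^mu|=O(\delta^{2-m})$ for $m\leq3$. Since $\Delta(w_L-w_\kappa)=\psi_L-\psi_\kappa$, the normal graph of $u$ has mean curvature
$$
H_\Sigma-\Delta u+o(1)=h+\sum_js_j\,\psi_\kappa(d_j/\delta)+O(L^{-1/2})+o(1).
$$
Near the point over $p_j$, write this hypersurface as a graph over its tangent plane, with coordinate $\xi$. Then $|\xi|=(1+o(1))\,d_j$, and lemma \ref{lneck} applies with $a=\kappa$ and $s=s_j$. The discs involved are disjoint.

We obtain a hypersurface with boundary, whose mean curvature is within $2\eps$ of $h$ when $L$ is large and $\delta$ is small. It has one half-neck of sign $s_j$ for each $j$. The position $z_j$ of this half-neck is within $o(1)$ of the contact element of $\Sigma$ at $p_j$.

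\medskip
{\bf Step 2: optional half-necks in the reserve}

\medskip
Define $a$ by $\max\psi_a=\eps$, and take a maximal $3a\delta$-separated subset $\{q_l\}$ of $R$. For small $\delta$, the discs of radius $a\delta$ around the $q_l$ are disjoint from each other and from the region modified in step 1.

In each of these discs, independently of the others, we may either do nothing or insert a half-neck of either sign $s$, by lemma \ref{lneck}. The mean curvature stays within $2\eps$ of $h$. The position $z_l^s$ of the half-neck depends only on $l$ and $s$, and it is within $o(1)$ of the contact element at $q_l$.

The balls of radius $3a\delta$ around the $q_l$ cover $R$, and $a^{-n}=\eps/\max\psi$. So there is $c=c(n)>0$ such that, for continuous $\phi\geq0$,
\begin{equation}\label{cap}
\frac{\delta^n}2\sum_l\phi(q_l)\geq c\,\eps\int_R\phi-o(1).
\end{equation}
This is the constant $c$ of the proposition.

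\medskip
{\bf Step 3: a symmetric distribution of half-necks}

\medskip
We restore the index $i$ and set, for $s=\pm$,
$$
M^s(z)=\delta^n\sum_iw_i\sum_{s_{i,j}=s}k(z_{i,j},z),\qquad N^s(z)=\frac{\delta^n}2\sum_iw_i\sum_lk(z_{i,l}^s,z).
$$
By \eqref{quad} and \eqref{cap} we have, uniformly in $z$,
$$
M^s=\theta*\mu^s+O(L^{-1/2})+o(1),\qquad N^s\geq c\,\eps\;\theta*\lambda-o(1).
$$
Moreover $M^s$ is supported within $o(1)$ of $\supp(\theta*\mu^s)$. By compactness, the strict inequality (b) holds with a uniform margin on a neighborhood of that support. So we can fix $L$, and then $\delta$, such that
$$
\big(M^s(\bar z)-M^s(z)\big)_+\leq N^s(z)\quad\text{for all }z\in P .
$$
Write the left-hand side as $\pi^s(z)N^s(z)$, where $\pi^s$ is a Borel function with values in $[0,1]$.

We now define a random hypersurface with boundary. Choose $i$ with probability proportional to $w_i$, and choose a rigid motion $g$ with law $\theta$. Modify $\Sigma_i$ as in step 1. At each $q_{i,l}$, insert a half-neck of sign $s$ with probability $\frac12\pi^s(gz_{i,l}^s)$, for $s=\pm$, and do nothing with the remaining probability. Finally apply $g$.

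The expected distribution of the positions of the half-necks of sign $s$ has a density proportional to
$$
M^s(z)+\pi^s(z)N^s(z)=\max\big(M^s(z),M^s(\bar z)\big).
$$
This density is invariant under $z\mapsto\bar z$.

\medskip
{\bf Step 4: pair the half-necks}

\medskip
Partition a compact part of $P$, invariant under $z\mapsto\bar z$ and containing all possible positions, into finitely many Borel cells of very small diameter. We require that $z\mapsto\bar z$ sends each cell $B$ onto another cell $B^*$.

For an outcome of step 3, let $m_s(B)$ be the number of half-necks of sign $s$ with position in $B$. Consider the integer vector $v=(m_s(B)-m_s(B^*))_{s,B}$. It has expectation zero, and the pair $(i,v)$ takes finitely many values. Restrict to the values of positive probability. The linear system $\sum x_{(i,v)}\,v=0$ has integer coefficients and a positive real solution. So it has a positive integer solution.

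Take $x_{(i,v)}$ copies of one outcome for each of these values. In their disjoint union, the half-necks of sign $s$ positioned in $B$ are exactly as numerous as those positioned in $B^*$. We pair them.

Recall that $\delta$ is fixed and that there are only finitely many shapes up to rigid motion. If the cells are small enough, we can move the inner part of each half-neck by a small rigid motion, cut off in its outer part, so that paired half-necks have positions $z$ and $\bar z$ exactly. This changes the mean curvature by less than $\eps$. Two paired half-necks now have the same waist and the same normal along it, and they lie on opposite sides of it.

\medskip
{\bf End of the proof:}

\medskip
Near its waist, a half-neck of sign $s$ and curvature $h_0$ is one half of the hypersurface of revolution with radius $\tau\varrho(t/\tau)$ at height $t$, where
$$
\frac{n-1}{\varrho\sqrt{1+\varrho'^2}}-\frac{\varrho''}{(1+\varrho'^2)^{3/2}}=s\tau h_0,\qquad\varrho(0)=1,\quad\varrho'(0)=0 .
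$$
On a fixed interval around $0$, the solution $\varrho$ depends smoothly on the small parameter $\tau h_0$. Given two paired half-necks with curvatures $h_1$ and $h_2$, we interpolate between their profiles with a fixed cut-off function. This changes $\varrho$ by $O(\tau|h_1-h_2|)$ in $C^2$. After scaling back, the mean curvature of the junction is $h_1+O(|h_1-h_2|)$, with a constant depending only on $n$. Doing this for all pairs gives a smooth closed immersed hypersurface $\Sigma'$ with a continuous unit normal.

Every point $x$ of $\Sigma'$ comes from a point of some $\Sigma_i$ at distance less than $2\sigma$ from $x$, or from two such points if $x$ is on a junction. If $x\notin E_{2\sigma}$, these points are outside $E$. By (a) and the choice of $\sigma$, their residual curvatures are within $2\eps$ of $H(x)$. Therefore $|H_{\Sigma'}(x)-H(x)|<C\eps$, with $C=C(n)$.

Finally, suppose that $f_i^+(y)>0$. For large $L$, the cell of step 1 containing $y$ receives at least one point. Every index $i$ occurs in step 4. So $\Sigma'$ contains a complete neck within distance $2\sigma$ of $y$. By \eqref{del}, the normals along this neck cover $\Sn$ except for two caps of radius $O(\delta)$. This gives the last assertion.\hfill$\square$

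\end{document}
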